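\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\bi}{\mathbf i}
\newcommand{\PM}{\mathrm{Prob}_c}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dir}{Dir}

\title{Independence, Convolutions and the Burgers Hierarchy}
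\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a continuous family of notions of independence which leads from tensor independence to free independence, and in which sums of independent random variables are described by an associative convolution. Each member is a positive, symmetric and trace preserving rule for mixed moments and gives rise to spreadability and exchangeability systems. The convolutions are the high temperature convolutions $\boxplus_\gamma$ of random matrix theory. We then show that there is no other way to interpolate. An associative convolution which has polynomial moments and obeys the perturbation bound for spectra is Boolean, monotone, antimonotone, or equal to $\boxplus_\gamma$ for some $\gamma\in[0,\infty]$. The proof identifies the infinitesimal generators with the flows of the Burgers hierarchy. In particular, no such convolution has the $q$-Gaussian law as its central limit when $0<|q|<1$.
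\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background: independence and convolutions}

A notion of independence is a rule which computes mixed moments from individual moments. If the rule preserves positivity, then the addition of independent self-adjoint variables defines a convolution of probability measures. By the work of Speicher \cite{Spe97}, Ben Ghorbal and Sch\"urmann \cite{BGS02} and Muraki \cite{Mur03}, there are only five associative rules: tensor, free, Boolean, monotone and antimonotone independence. In particular nothing lies between the first two.

Associativity of the rule is more than one needs, however. Cumulants exist for every exchangeability system \cite{Leh04} and, as shown by Hasebe and Lehner \cite{HL}, for every spreadability system. For the study of sums it is enough that the \emph{convolution} be associative. This leaves room for the following question.
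\begin{quote}
Which associative convolutions come from a positive notion of independence? Is there a path of them from classical to free convolution?
\end{quote}

One line of attack starts from operators. The $q$-Gaussian variables of Bo\.zejko and Speicher \cite{BS91} interpolate between classical and free Gaussians, but van Leeuwen and Maassen \cite{LM96} showed that they do not define a convolution. The $t$-freeness of Benaych-Georges and L\'evy \cite{BL11} does define a convolution, but this convolution is not linearized by cumulants. In mixtures along graphs, see \cite{GJ26} and the references there, the rule changes from one pair of algebras to another.

The other line starts from cumulants. Deformed $q$-cumulants were introduced by Nica \cite{Nic95} and Anshelevich \cite{Ans01}. Oravecz \cite{Ora05} showed that Nica's convolution is not positive, and the absence of a $q$-convolution is noted in \cite[Section~1.1]{HL}. A different deformation $\boxplus_\gamma$, $0\le\gamma\le\infty$, was found by Mergny and Potters \cite{MP22} and by Benaych-Georges, Cuenca and Gorin \cite{BCG22}. It is classical convolution for $\gamma=0$ and free convolution for $\gamma=\infty$. It describes the addition of $N\times N$ ``$\beta$-matrices'' in the limit $\beta N\to2\gamma$, where actual matrices are not available, and it is defined through a transform. Its positivity, left open in these papers, is equivalent to the stability of Markov--Krein transforms under classical convolution, for which we refer to the recent preprint of Mergny \cite{Mer26}. We claim no priority for positivity as such; it is not used below and is recovered as a by-product. For the Gaussian laws of this family there is a matrix model due to Allez and Guionnet \cite{AG13}. To our knowledge no notion of independence behind $\boxplus_\gamma$ has been known.

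\subsection{Main objectives of the present paper}

Our first goal is to construct this notion of independence. It applies to arbitrary noncommutative probability spaces and provides a continuous path of positive rules from tensor to free independence. By Muraki's theorem the rules in the interior of the path are not associative, but their convolutions are.

Our second goal is to show that this path, together with the Boolean, monotone and antimonotone convolutions, is the complete answer to the question above. For this part no rule for mixed moments is needed. We classify binary operations on probability measures under three axioms, and we do not assume commutativity.

\subsection{Main results and structure of the paper}

In Section~\ref{sec:def} we define products with calculation rule (Definition~\ref{def:product}) and recall the operation $\boxplus_\gamma$. In Section~\ref{sec:construction} we prove the existence theorem.

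\begin{theorem}\label{thm:A}
There is a family $(\circledast_\gamma)_{0\le\gamma\le\infty}$ of products with calculation rule which has the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Each $\circledast_\gamma$ is positive, symmetric, unit preserving and tracial.
\item Let $a$ and $b$ be self-adjoint elements of $C^*$-probability spaces $(\cA_1,\varphi_1)$ and $(\cA_2,\varphi_2)$, with distributions $\mu$ and $\nu$. Then $a+b$ has distribution $\mu\boxplus_\gamma\nu$ with respect to $\varphi_1\circledast_\gamma\varphi_2$.
\item The coefficients of $\circledast_\gamma$ depend continuously on $\gamma\in[0,\infty]$. The product $\circledast_0$ is the tensor product and $\circledast_\infty$ is the free product.
\end{enumerate}
\end{theorem}

The same products also realize the multiplicative analogue of $\boxplus_\gamma$ (Proposition~\ref{prop:sum}). They yield positive spreadability and exchangeability systems whose univariate cumulants linearize $\boxplus_\gamma$ (Corollary~\ref{cor:systems}).

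In Sections~\ref{sec:ode} and \ref{sec:class} we prove the converse. Let $\PM$ be the set of compactly supported probability measures on $\R$, and put $\|\mu\|=\max\{|x|:x\in\supp\mu\}$. We call a binary operation $\star$ on $\PM$ a \emph{convolution} if it satisfies the following axioms.
\begin{enumerate}[label=\rm(C\arabic*)]
\item\label{C1} \emph{Associativity}: $\star$ is associative and has neutral element $\delta_0$.
\item\label{C2} \emph{Universality}: each moment of $\mu\star\nu$ is a polynomial in finitely many moments of $\mu$ and $\nu$.
\item\label{C3} \emph{Spectral inclusion}: the supports of $\mu\star\nu$ and $\nu\star\mu$ are contained in
\[
(\supp\mu\cup\{0\})+\bigl[-\|\nu\|,\|\nu\|\bigr].
\]
\end{enumerate}
The last axiom is the usual bound for the spectrum of a perturbed self-adjoint operator. The point $0$ is added in order to allow nonunital embeddings.

\begin{theorem}\label{thm:B}
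The convolutions are exactly the Boolean, monotone and antimonotone convolutions and the operations $\boxplus_\gamma$, $0\le\gamma\le\infty$.
\end{theorem}

The main step is that \ref{C3} forces the generators of $\star$ to be differential polynomials in the Cauchy transform $G$ and in $1/z$. Apart from three exceptional cases, the generator in the direction of the variance is the viscous complex Burgers equation
\[
\partial_tG=\frac\omega2\,G''-(1-\omega)\,GG',\qquad \omega=\frac1{1+\gamma},
\]
and the other generators are its higher symmetries. Together the two theorems answer the question.

\begin{corollary}\label{cor:C}
The associative operations on $\PM$ which are induced by positive products with calculation rule are exactly those listed in Theorem~\ref{thm:B}.
\end{corollary}

In Section~\ref{sec:CLT} we discuss the central limit theorem and rule out $q$-convolutions. We conclude with some open problems. The material on Dirichlet means and on differential polynomials is collected in two appendices.

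\section{Products and convolutions}\label{sec:def}

\subsection{Notation and terminology}

Algebras are complex and need not be unital, and $\cA_1\sqcup\cA_2$ denotes the nonunital free product. A functional on a $*$-algebra is a \emph{state} if its unital extension to the unitization is positive. We write $\mathcal P_n$ for the lattice of set partitions of $[n]=\{1,\dots,n\}$. For a multiindex $\bi=(i_1,\dots,i_n)$, the partition of $[n]$ into the level sets of $\bi$ is denoted by $\ker\bi$. For $S\subseteq[n]$, the product of the $x_r$, $r\in S$, in increasing order is denoted by $x_S$.

The moments of a measure $\mu$ are $m_n(\mu)$, and $D_\lambda\mu$ is its image under $x\mapsto\lambda x$. The distribution of a self-adjoint element $a$ is $\mu_a$. We write $(c)_n=c(c+1)\cdots(c+n-1)$. We shall often use that the set of vectors $(m_1(\mu),\dots,m_n(\mu))$, $\mu\in\PM$, has nonempty interior, so that a polynomial identity between moments holds identically.

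\subsection{Products with calculation rule}

\begin{defi}\label{def:product}
A \emph{product with calculation rule} assigns to linear functionals $\varphi_i$ on algebras $\cA_i$, $i=1,2$, a linear functional $\varphi_1\odot\varphi_2$ on $\cA_1\sqcup\cA_2$. This functional restricts to $\varphi_i$ on $\cA_i$, and there are universal coefficients $s(\sigma;\bi)\in\C$ such that
\begin{equation}\label{eq:rule}
(\varphi_1\odot\varphi_2)(x_1\cdots x_n)=\sum_{\sigma\le\ker\bi}s(\sigma;\bi)\prod_{S\in\sigma}\varphi_{i(S)}(x_S)
\end{equation}
for all $\bi\in\{1,2\}^n$ and $x_r\in\cA_{i_r}$. Here $i(S)$ is the value of $\bi$ on $S$. The product is called
\begin{enumerate}[label=\rm(\roman*)]
\item \emph{positive} if products of states are states;
\item \emph{symmetric} if $\varphi_1\odot\varphi_2=\varphi_2\odot\varphi_1$;
\item \emph{unit preserving} if products of unital functionals on unital algebras descend to the unital free product;
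\item \emph{tracial} if products of traces are traces.
\end{enumerate}
\end{defi}

Associativity is not required. By \eqref{eq:rule} such a product is compatible with homomorphisms of the algebras $\cA_i$. If the $\cA_i$ are $C^*$-algebras and the product is positive, then the GNS representation of a product of states is bounded, because $\|x\|^2-x^*x$ is a square in the unitization of $\cA_i$. We may therefore use continuous functional calculus.

It is convenient to rewrite \eqref{eq:rule} in terms of tensor cumulants $\kappa$, which are defined by $\varphi(x_1\cdots x_n)=\sum_{\sigma\in\mathcal P_n}\prod_{S\in\sigma}\kappa(x_r:r\in S)$. This gives
\begin{equation}\label{eq:weights}
(\varphi_1\odot\varphi_2)(x_1\cdots x_n)=\sum_{\sigma\le\ker\bi}t(\sigma;\bi)\prod_{S\in\sigma}\kappa(x_r:r\in S),
\qquad t(\sigma;\bi)=\sum_{\sigma\le\rho\le\ker\bi}s(\rho;\bi).
\end{equation}
The \emph{weights} $t(\sigma;\bi)$ determine the coefficients by M\"obius inversion. For the tensor product all weights are equal to $1$.

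Each weight is itself a mixed moment. Let $\cA_1$ and $\cA_2$ each be generated by infinitely many independent symmetric $\pm1$-valued random variables, which we call \emph{signs}. A \emph{link} of $\sigma$ is a pair of consecutive elements of a block $S$. Attach to each link $e$ its own sign $\varepsilon_e\in\cA_{i(S)}$, and put $x_r=\prod_{e\ni r}\varepsilon_e$.

\begin{lemma}\label{lem:signs}
For these variables $(\varphi_1\odot\varphi_2)(x_1\cdots x_n)=t(\sigma;\bi)$. In particular $|t(\sigma;\bi)|\le1$ if $\odot$ is positive and unit preserving.
\end{lemma}

\begin{proof}
The product $\prod_{S\in\rho}\varphi_{i(S)}(x_S)$ is $1$ if every link of $\sigma$ lies in a block of $\rho$, that is, if $\rho\ge\sigma$. Otherwise it is $0$. The bound holds because the $x_r$ are unitary.
\end{proof}

Let $\odot$ be positive and let $\mu,\nu\in\PM$. Take $\cA_1=C(\supp\mu)$ and $\cA_2=C(\supp\nu)$, with the states given by $\mu$ and $\nu$, and let $a$ and $b$ be the identity functions. The \emph{induced operation} assigns to $(\mu,\nu)$ the distribution of $a+b$.

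\begin{prop}\label{prop:induced}
The operation induced by a positive product has neutral element $\delta_0$ and satisfies \ref{C2} and \ref{C3}.
\end{prop}

\begin{proof}
If $\nu=\delta_0$ then $b=0$, and likewise for $\mu$. Axiom \ref{C2} follows from \eqref{eq:rule}. In the GNS representation the spectrum of $a$ lies in $\supp\mu\cup\{0\}$, and $\|b\|\le\|\nu\|$. The same holds with the roles exchanged, and \ref{C3} follows.
\end{proof}

\begin{exa}\label{exa:five}
The five natural products are positive, so they induce convolutions. These are classical convolution $\boxplus_0$, free convolution $\boxplus_\infty$, and the Boolean and monotone convolutions \cite{SW97,Mur00}
\[
F_{\mu\uplus\nu}=F_\mu+F_\nu-z,\qquad F_{\mu\triangleright\nu}=F_\mu\circ F_\nu,
\]
together with the antimonotone convolution $\mu\triangleleft\nu=\nu\triangleright\mu$. Here $F_\mu=1/G_\mu$ and $G_\mu(z)=\int(z-x)^{-1}\mu(dx)$.
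\end{exa}

\subsection{The high temperature convolutions}

Let $0<\gamma<\infty$. To each $\mu\in\PM$ there corresponds a random variable $X_\mu$, its \emph{Dirichlet mean}, with values in the convex hull of $\supp\mu$. Its distribution is characterized by
\begin{equation}\label{eq:MK}
\E(1-uX_\mu)^{-\gamma}=\exp\Bigl(-\gamma\int\log(1-ux)\,\mu(dx)\Bigr),
\end{equation}
valid whenever $1-ux>0$ on that convex hull; see Appendix~\ref{app:dir}. Expansion in $u$ shows that the moments of $X_\mu$ and of $\mu$ are related by an invertible triangular polynomial map.

The operation $\boxplus_\gamma$ on moment sequences is obtained by transporting classical convolution through this map \cite{MP22,BCG22}. It is therefore associative and commutative. A measure $\rho$ has the moments of $\mu\boxplus_\gamma\nu$ if and only if
\[
X_\rho\overset d=X_\mu+X'_\nu,
\]
where the prime indicates independence.

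For $\mu,\nu\in\PM$ supported in $(0,\infty)$ we put
\begin{equation}\label{eq:H}
H_\gamma(\mu,\nu)=-\frac1\gamma\log\E(X_\mu+X'_\nu)^{-\gamma}
=-\frac1\gamma\log\E\exp\Bigl(-\gamma\int\log(x+X_\nu)\,\mu(dx)\Bigr).
\end{equation}
This function is symmetric. It is weakly continuous on measures supported in a fixed compact subinterval of $(0,\infty)$.

\begin{exa}
For centered $\mu$, equation \eqref{eq:MK} gives
\[
\E X_\mu^2=\frac{m_2}{\gamma+1},\qquad \E X_\mu^4=\frac{6m_4+3\gamma m_2^2}{(\gamma+1)(\gamma+2)(\gamma+3)}.
\]
Hence, for centered $\mu$ and $\nu$, variances add and
\begin{equation}\label{eq:m4}
m_4(\mu\boxplus_\gamma\nu)=m_4(\mu)+m_4(\nu)+(4+2\omega)\,m_2(\mu)m_2(\nu),\qquad\omega=\frac1{1+\gamma}.
\end{equation}
This formula also holds for $\gamma=0$ and $\gamma=\infty$.
\end{exa}

\section{Construction of the products}\label{sec:construction}

\subsection{Dirichlet flags}

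A \emph{tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$. Inclusions are unital and preserve the trace. Fix $\theta>0$, and let $\Dir_K(\theta)$ be the Dirichlet distribution with $K$ parameters equal to $\theta$.

\begin{defi}\label{def:flag}
For every tracial algebra $\cM$ and every $K\ge1$ we define a tracial algebra $\cF_K(\cM)\supseteq\cM$, together with projections $p_1,\dots,p_K\in\cF_K(\cM)$ of trace $1/K$ and sum $1$. For $K=1$ we take $\cF_1(\cM)=\cM$ and $p_1=1$. For $K\ge2$ we proceed recursively in two steps.
\begin{enumerate}[label=\arabic*.]
\item Let $w=(w_1,\dots,w_K)$ have distribution $\Dir_K(\theta)$, and put $\cM_1=L^\infty(w)\otimes\cM^{\otimes K}$. Write $x^{[j]}$ for the copy of $x\in\cM$ in the $j$-th factor. Choose, measurably in $w$, an orthogonal matrix $O$ with first column $(\sqrt{w_1},\dots,\sqrt{w_K})$. We embed $\cM$ into $M_K(\cM_1)$ by
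\[
x\mapsto O^*\operatorname{diag}(x^{[1]},\dots,x^{[K]})\,O,
\]
and we put $p_1=e_{11}$. Then
\begin{equation}\label{eq:corner}
p_1xp_1=e_{11}\otimes\sum_{j=1}^Kw_jx^{[j]},\qquad x\in\cM.
\end{equation}
\item The complementary corner is $\cM'=M_{K-1}(\cM_1)$. Form $\cF_{K-1}(\cM')$ and call its projections $p_2,\dots,p_K$. This algebra contains a unital copy of the scalar matrices $M_{K-1}$. It therefore equals $M_{K-1}(\cM_2)$, where $\cM_2\supseteq\cM_1$ is the relative commutant of $M_{K-1}$. We put $\cF_K(\cM)=M_K(\cM_2)$ and identify $\cF_{K-1}(\cM')$ with its lower right corner.
\end{enumerate}
\end{defi}

\begin{remark}
Compressions and rank one perturbations along a vector with Dirichlet weights are a standard tool for $\beta$-ensembles; see Forrester and Rains \cite{FR05}. There the vector is chosen in an eigenbasis of one given matrix. The tensor copies in \eqref{eq:corner} make $p_1$ behave like such a vector for \emph{all} self-adjoint $x\in\cM$ at once. This is what the induction below needs.
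\end{remark}

The next proposition is the heart of the construction.

\begin{prop}\label{prop:det}
Let $R\ge1$ and $\gamma>0$. There is a constant $C=C(R,\gamma)$ with the following property. Suppose that $K\theta\le\gamma$, that $a\in\cM$ satisfies $R^{-1}\le a\le R$, and that $\beta_1,\dots,\beta_K\in[R^{-1},R]$. Then in $\cF_K(\cM)$
\[
\Bigl|\tau\log\Bigl(a+\sum_{k=1}^K\beta_kp_k\Bigr)-H_{K\theta}\Bigl(\mu_a,\frac1K\sum_{k=1}^K\delta_{\beta_k}\Bigr)\Bigr|\le C\theta.
\]
\end{prop}

\begin{proof}
Write $\Tr=K\tau$ and $h(s)=\Tr\log(a+s)$ for $s>0$. By \eqref{eq:H} and Appendix~\ref{app:dir}, $K$ times the second term equals
\[
T_K(a;\beta)=-\frac1\theta\log\E\,e^{-\theta h(Y)},\qquad Y=\sum_kv_k\beta_k,\quad v\sim\Dir_K(\theta).
\]
We show by induction on $K$, for all $\cM$ and $a$ simultaneously, that $\Tr\log(a+\sum\beta_kp_k)$ differs from $T_K(a;\beta)$ by at most $CK\theta$. Here $C$ is the constant of Lemma~\ref{lem:onestep} for $\Lambda=R^2$. For $K=1$ the two quantities are equal, so let $K\ge2$.

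\smallskip\noindent\emph{Step 1: the Schur complement.}
The Fuglede--Kadison determinant is multiplicative \cite{FK52}. A unipotent triangular $2\times2$ block matrix has determinant $1$, because it is similar to its square. So the determinant of a positive invertible block matrix is the product of the determinants of its upper left corner and of the Schur complement.

Decompose $a$ with respect to $p_1$ and $1-p_1$, and put
\[
a'=a_{22}-a_{21}(a_{11}+\beta_1)^{-1}a_{12}\in\cM',\qquad c=\Tr\log(a_{11}+\beta_1),
\]
where logarithms of elements of a corner are taken in that corner. We have $a'\le a_{22}\le R$. Also $a'\ge R^{-1}$, because $(a')^{-1}$ is a corner of $(a+\beta_1p_1)^{-1}$. For every positive $b'\in\cF_{K-1}(\cM')$,
\begin{equation}\label{eq:schur}
\Tr\log(a+\beta_1p_1+b')=c+\Tr\log(a'+b').
\end{equation}
Take $b'=\sum_{k\ge2}\beta_kp_k$ and apply the induction hypothesis to $a'\in\cM'$. It then remains to prove
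\begin{equation}\label{eq:goal}
\bigl|T_K(a;\beta)-c-T_{K-1}(a';\beta_2,\dots,\beta_K)\bigr|\le C\theta.
\end{equation}

\smallskip\noindent\emph{Step 2: the distribution of $a'$.}
Put $\tilde h(s)=\Tr\log(a'+s)$, and use \eqref{eq:schur} with $b'=s(1-p_1)$. With $y=p_1(a+s)^{-1/2}$ we obtain
\begin{align*}
c+\tilde h(s)&=\Tr\log\bigl(a+s+(\beta_1-s)p_1\bigr)=h(s)+\Tr\log\bigl(1+(\beta_1-s)y^*y\bigr)\\
&=h(s)+\Tr\log\bigl(1+(\beta_1-s)yy^*\bigr)=h(s)+\Tr\log\Bigl(p_1\frac{a+\beta_1}{a+s}p_1\Bigr).
\end{align*}
The copies $a^{[j]}$ commute. They are independent random variables with distribution $\mu_a$, and they are independent of $w$. So \eqref{eq:corner} gives
\begin{equation}\label{eq:shift}
c+\tilde h(s)=h(s)+\E\log\sum_{j=1}^Kw_jt_j,
\end{equation}
where the $t_j$ are independent with the distribution $\rho_s$ of $(a+\beta_1)/(a+s)$. For $s\in[R^{-1},R]$ the measure $\rho_s$ is supported in $[R^{-2},R^2]$.

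\smallskip\noindent\emph{Step 3: removing one Dirichlet weight.}
We have $Y=B\beta_1+(1-B)Y'$, where $B\sim\mathrm{Beta}(\theta,(K-1)\theta)$ and $Y'$ is the variable occurring in $T_{K-1}$, and $B$ and $Y'$ are independent. Given $Y'=s$, we have $a+Y=(1-B)(a+s)+B(a+\beta_1)$ and therefore
\[
h(Y)=h(s)+K\int\log(1-B+Bt)\,\rho_s(dt).
\]
By Lemma~\ref{lem:onestep} and \eqref{eq:shift},
\[
\E\bigl[e^{-\theta h(Y)}\bigm|Y'=s\bigr]=e^{-\theta(c+\tilde h(s))+\eta(s)},\qquad|\eta(s)|\le C\theta^2.
\]
Averaging over $Y'$ and taking logarithms yields \eqref{eq:goal}.
\end{proof}

All mixed moments of $\cM$ and the projections can be computed recursively, as follows. For $\pi\in\mathcal P_r$ and $c=K\theta$ put
\begin{equation}\label{eq:ewens}
e_K(\pi)=\sum_{\ker\mathbf j=\pi}\E\,w_{j_1}\cdots w_{j_r}
=\prod_{i=0}^{|\pi|-1}\Bigl(1-\frac iK\Bigr)\cdot\frac{c^{|\pi|-1}\prod_{S\in\pi}(1+c/K)_{|S|-1}}{(c+1)_{r-1}}.
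\end{equation}
These numbers are nonnegative and sum to $1$. They are Lipschitz functions of $c$ on bounded subsets of $[0,\infty)$, uniformly in $K$.

\begin{lemma}\label{lem:rec}
Let $0\le k<N$, $K=N-k$ and $Q=p_{k+1}+\dots+p_N$ in $\cF_N(\cM)$. If $y_1,\dots,y_r$ belong to the algebra generated by $\cM$ and $p_1,\dots,p_k$, then
\[
\tau(p_{k+1}y_1\cdots p_{k+1}y_r)=\frac1N\sum_{\pi\in\mathcal P_r}e_K(\pi)\prod_{S\in\pi}\frac NK\,\tau\Bigl(\prod_{j\in S}y_jQ\Bigr).
\]
\end{lemma}

\begin{proof}
For $k=0$ this follows from \eqref{eq:corner}. For $k\ge1$, neither side changes when $y_j$ is replaced by $(1-p_1)y_j(1-p_1)$. Since $p_2,\dots,p_k\le1-p_1$, this element belongs to the algebra generated by $\cM'$ and $p_2,\dots,p_k$. Now apply induction in $\cF_{N-1}(\cM')$, whose trace is $\frac N{N-1}\tau$.
\end{proof}

\subsection{Definition of the products and sums of independent variables}

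Let $0<\gamma<\infty$ and $N\ge1$, and take $\theta=\gamma/N$. Let $\cW_N=\cF_N(\C^N)$, where $\C^N$ carries the uniform trace. This algebra contains two partitions of unity: the minimal projections $p^1_1,\dots,p^1_N$ of $\C^N$, and the projections $p^2_k=p_k$.

Given unital algebras $\cA_i$ with unital functionals $\varphi_i$, define unital homomorphisms
\[
\iota_i\colon\cA_i\to\cW_N\otimes\cA_1^{\otimes N}\otimes\cA_2^{\otimes N},\qquad\iota_i(x)=\sum_{k=1}^Np^i_k\otimes x^{[i,k]},
\]
where $x^{[i,k]}$ is $x$ placed in the $k$-th copy of $\cA_i$. Let $\varphi_1\odot_N\varphi_2$ be the pullback of $\tau\otimes\varphi_1^{\otimes N}\otimes\varphi_2^{\otimes N}$ to the free product. For general algebras we pass to the unitizations first. Expanding a word shows that \eqref{eq:rule} holds with
\[
s(\sigma;\bi)=\sum\tau(p^{i_1}_{k_1}\cdots p^{i_n}_{k_n}),
\]
the sum being over all $\mathbf k$ with $\ker\bi\wedge\ker\mathbf k=\sigma$. Sums of this kind are familiar from traffic distributions \cite{Mal20}. By construction $\odot_N$ is a positive, unit preserving and tracial product with calculation rule. By Lemma~\ref{lem:signs} its weights are bounded by $1$.

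\begin{defi}
Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For $0<\gamma<\infty$ put
\[
\varphi_1\circledast_\gamma\varphi_2=\lim_{N\to\mathcal U}\tfrac12\bigl(\varphi_1\odot_N\varphi_2+\varphi_2\odot_N\varphi_1\bigr).
\]
Let $\circledast_0$ be the tensor product and $\circledast_\infty$ the free product.
\end{defi}

The limit exists because the weights are bounded. It is a product with calculation rule, and all properties in Theorem~\ref{thm:A}(i) pass to the limit. Part (ii) is well known for $\gamma\in\{0,\infty\}$, and otherwise it is contained in the following proposition.

\begin{prop}\label{prop:sum}
Let $0<\gamma<\infty$, and let $a\in\cA_1$ and $b\in\cA_2$ be self-adjoint elements of $C^*$-probability spaces with distributions $\mu$ and $\nu$. With respect to $\Phi=\varphi_1\circledast_\gamma\varphi_2$ the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item The distribution $\rho$ of $a+b$ satisfies $X_\rho\overset d=X_\mu+X'_\nu$.
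\item If $a$ and $b$ are positive and invertible, then the distribution $\rho$ of $a^{1/2}ba^{1/2}$ satisfies $X_\rho\overset d=X_\mu X'_\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\cA_1$ and $\cA_2$ are the commutative unital $C^*$-algebras generated by $a$ and $b$. Then $\Phi$ is a trace. It is the weak$^*$ limit of the defining states on the full free product.

Suppose first that $a$ and $b$ are positive and invertible. Let $x_k$ and $y_k$, $k\in[N]$, be independent samples from $\mu$ and $\nu$, with empirical measures $\mu_N$ and $\nu_N$. By Proposition~\ref{prop:det},
\[
(\varphi_1\odot_N\varphi_2)\bigl(\log(a+b)\bigr)=\E\,\tau\log\Bigl(\sum_kx_kp^1_k+\sum_ky_kp^2_k\Bigr)=\E H_\gamma(\mu_N,\nu_N)+O(1/N).
\]
The law of large numbers, together with the continuity and symmetry of $H_\gamma$, gives
\begin{equation}\label{eq:logsum}
\Phi\bigl(\log(a+b)\bigr)=H_\gamma(\mu,\nu).
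\end{equation}

For (i), apply \eqref{eq:logsum} to $a+s/2$ and $b+s/2$. By \eqref{eq:MK} we get $\E(s+X_\rho)^{-\gamma}=\E(s+X_\mu+X'_\nu)^{-\gamma}$ for all large $s$. So all moments agree.

For (ii), let $u>0$. Multiplicativity of the determinant and \eqref{eq:logsum} give
\begin{align*}
\Phi\bigl(\log(1+ua^{1/2}ba^{1/2})\bigr)&=\Phi(\log a)+\Phi\bigl(\log(a^{-1}+ub)\bigr)\\
&=-\frac1\gamma\log\E\exp\Bigl(-\gamma\int\log(1+uxX_\nu)\,\mu(dx)\Bigr).
\end{align*}
By \eqref{eq:MK} this says that $\E(1+uX_\rho)^{-\gamma}=\E(1+uX_\mu X'_\nu)^{-\gamma}$.
\end{proof}

\subsection{Dependence on the parameter}

We now prove Theorem~\ref{thm:A}(iii). Denote the weights of $\circledast_\gamma$ by $t_\gamma(\sigma;\bi)$.

\begin{prop}
The weights $t_\gamma(\sigma;\bi)$ are continuous in $\gamma\in(0,\infty)$.
\end{prop}

\begin{proof}
Fix $n$, and let $\gamma$ and $\gamma'$ lie in a bounded interval. Consider words $a_1b_1\cdots a_mb_m$ with $m\le n$, where the $a_i\in\C^N$ are contractions and $b_i=\sum_j\beta_{ij}p_j$ with $|\beta_{ij}|\le1$. Say that a word has \emph{level} $k$ if each $\beta_{ij}$ is independent of $j$ for $j>k$. Let $d_k$ be the largest difference between the traces of a word of level $k$ in the two algebras $\cW_N$ built from $\gamma$ and from $\gamma'$. Then $d_0=0$.

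In a word of level $k+1$, write $b_i=b_i'+c_ip_{k+1}$ with $b_i'$ of level $k$ and $|c_i|\le2$, and expand. One term is a word of level $k$. To each of the other terms we apply Lemma~\ref{lem:rec}, after a cyclic rotation. The products $\prod_{j\in S}y_jQ$ which occur are again words of level $k$, and their traces have modulus at most $K/N$. By \eqref{eq:ewens} it follows that
\[
d_{k+1}\le d_k+\frac CN\Bigl(\frac N{N-k}\,d_k+|\gamma-\gamma'|\Bigr),
\]
where $C$ depends only on $n$ and on the interval.

Let $\eta>0$. The discrete Gronwall inequality gives $d_k\le C_\eta|\gamma-\gamma'|$ for $k\le(1-\eta)N$. Every word can be turned into a word of level $k$ at a cost of at most $2n(N-k)/N$ in trace. Hence
\[
d_N\le C_\eta|\gamma-\gamma'|+4n(\eta+1/N).
\]
By Lemma~\ref{lem:signs}, a weight of $\odot_N$ of order $n$ is an average of traces of such words, and the average does not depend on $\gamma$. Letting $N\to\mathcal U$ we get $|t_\gamma-t_{\gamma'}|\le C_\eta|\gamma-\gamma'|+4n\eta$.
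\end{proof}

\begin{prop}
Let $0<\gamma<\infty$, $\omega=1/(1+\gamma)$, $\bi\in\{1,2\}^n$ and $\sigma\le\ker\bi$.
\begin{enumerate}[label=\rm(\roman*)]
\item We have $|t_\gamma(\sigma;\bi)-1|\le n^2\sqrt{1-\omega}$.
\item If $\bi$ is alternating and $\sigma$ has no singleton, then $|t_\gamma(\sigma;\bi)|\le\omega^{1/4}$.
\end{enumerate}
Consequently $\circledast_\gamma$ tends to the tensor product as $\gamma\to0$ and to the free product as $\gamma\to\infty$.
\end{prop}

\begin{proof}
We work with the algebras of signs and the variables $x_r$ of Lemma~\ref{lem:signs}. The product state $\Phi$ is a trace. Since the product is unit preserving, $\Phi(xy)=\varphi_1(x)\varphi_2(y)$ for $x\in\cA_1$ and $y\in\cA_2$. Let $\varepsilon\in\cA_1$ and $\eta\in\cA_2$ be centered self-adjoint unitaries. Then $\Phi((\varepsilon+\eta)^4)=6+2\Phi(\varepsilon\eta\varepsilon\eta)$, so \eqref{eq:m4} gives
\begin{equation}\label{eq:cross}
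\Phi(\varepsilon\eta\varepsilon\eta)=\omega,\qquad\|\varepsilon\eta-\eta\varepsilon\|_2^2=2-2\omega.
\end{equation}

(i) Each $x_r$ is $1$ or a centered self-adjoint unitary. At most $n^2/4$ transpositions of neighbouring letters from different algebras move all letters from $\cA_1$ to the left. The resulting word equals $1$, because every sign occurs twice. Now use \eqref{eq:cross}.

(ii) Let $\varepsilon$ be a sign, and let $U,V,W$ be words in other signs. Let $\varepsilon_1,\varepsilon_2,\dots$ be unused signs from the same algebra as $\varepsilon$. Permuting the signs does not change $\Phi$. Hence $\Phi(U\varepsilon W\varepsilon V)=\Phi(UZV)$ for $Z=\frac1M\sum_{m\le M}\varepsilon_mW\varepsilon_m$. Using $|\Phi(UZV)|\le\|Z\|_2$ and letting $M\to\infty$, we obtain
\begin{equation}\label{eq:avg}
|\Phi(U\varepsilon W\varepsilon V)|^2\le\Phi(\varepsilon_1W\varepsilon_1\varepsilon_2W^*\varepsilon_2).
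\end{equation}

Choose a link $\{r,r'\}$ of $\sigma$ with $r'-r>0$ minimal, and let $\varepsilon$ be its sign. Since $\bi$ is alternating, $r'-r\ge2$. Apply \eqref{eq:avg} to $x_1\cdots x_n$ with $W=x_{r+1}\cdots x_{r'-1}$.

By minimality no sign occurs twice in $W$. Since $\sigma$ has no singleton, the letter $x_{r'-1}$ contains a sign $\eta$, and $\eta$ and $\varepsilon$ lie in different algebras. The right hand side of \eqref{eq:avg} thus has the form $\Phi(U'\eta\,\varepsilon_1\varepsilon_2\,\eta V')$, where $\eta$ does not occur in $U'$ or $V'$. A second application of \eqref{eq:avg} bounds its square by
\[
\Phi(\eta_1\varepsilon_1\varepsilon_2\eta_1\eta_2\varepsilon_2\varepsilon_1\eta_2)=\Phi\bigl((\eta_1\eta_2\,\varepsilon_1\varepsilon_2)^2\bigr)=\omega.
\]
This proves (ii).

The limit $\gamma\to0$ follows from (i). By (ii) and \eqref{eq:weights}, all alternating moments of centered elements tend to $0$ as $\gamma\to\infty$. Since the products are unit preserving, the usual centering procedure shows that all mixed moments converge to those of the free product. By Lemma~\ref{lem:signs} the weights converge as well.
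\end{proof}

This completes the proof of Theorem~\ref{thm:A}. In view of Proposition~\ref{prop:induced}, each $\boxplus_\gamma$ is a convolution in the sense of \ref{C1}--\ref{C3}.

\subsection{Spreadability systems and cumulants}

Let $(\cA,\varphi)$ be a $C^*$-probability space. Write $x^{(i)}$ for the $i$-th copy of $x\in\cA$ in the unital free product of countably many copies of $\cA$. A state on this algebra which restricts to $\varphi$ on each copy is a \emph{spreadability system} if mixed moments are invariant under increasing maps of the upper indices. It is an \emph{exchangeability system} if they are invariant under all permutations. The cumulant $K_n(x,\dots,x)$ is the coefficient of $N$ in the $n$-th moment of $x^{(1)}+\dots+x^{(N)}$, see \cite{HL}.

\begin{corollary}\label{cor:systems}
Let $0<\gamma<\infty$. There are a spreadability system $\tilde\varphi$ and an exchangeability system $\bar\varphi$ for $(\cA,\varphi)$, both positive and both tracial if $\varphi$ is, with the following properties.
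\begin{enumerate}[label=\rm(\roman*)]
\item In both systems, for self-adjoint $x_1,\dots,x_n\in\cA$, the sum $x_1^{(1)}+\dots+x_n^{(n)}$ has distribution $\mu_{x_1}\boxplus_\gamma\cdots\boxplus_\gamma\mu_{x_n}$.
\item In both systems, for self-adjoint $x\in\cA$, we have $K_n(x,\dots,x)=\frac{(\gamma+1)_{n-1}}{(n-1)!}\,c_n$, where $c_n$ is the $n$-th classical cumulant of $X_{\mu_x}$.
\item Let $y$ be a self-adjoint polynomial in the first $n$ copies, and let $x\in\cA$ be self-adjoint. Then $y+x^{(n+1)}$ has distribution $\mu_y\boxplus_\gamma\mu_x$ with respect to $\tilde\varphi$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $\varphi_1=\varphi$ and $\varphi_{n+1}=\varphi_n\circledast_\gamma\varphi$. The product restricts to its factors and is compatible with homomorphisms. By induction on $n$, the restriction of $\varphi_n$ to any $r$ copies, taken in increasing order, is therefore $\varphi_r$. So the $\varphi_n$ define a spreadable state $\tilde\varphi$, and (i) and (iii) hold for it by Theorem~\ref{thm:A}.

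Average $\varphi_n$ over all permutations of the $n$ copies. By spreadability these averages are consistent, so they define an exchangeable state $\bar\varphi$. Property (i) survives the averaging because $\boxplus_\gamma$ is associative and commutative.

For (ii), note that the moments of $\rho=\mu_x^{\boxplus_\gamma N}$ and of $X_\rho$ are polynomials in $N$ without constant term, and that the linear term of $\E X_\rho^n$ is $Nc_n$. Comparing the terms linear in $N$ in \eqref{eq:MK} gives $\frac{(\gamma)_n}{n!}c_n=\frac\gamma nK_n$.
\end{proof}

\section{Generators and differential equations}\label{sec:ode}

Throughout this section and the next, $\star$ is an arbitrary convolution.

\subsection{Left and right generators}

Write $m_n(\mu\star\nu)=P_n(m,m')$, where $m$ and $m'$ are the moment sequences of $\mu$ and $\nu$. We give $m_k$ and $m'_k$ the weight $k$. By \ref{C3}, the polynomial $\lambda\mapsto m_n(D_\lambda\mu\star D_\lambda\nu)$ is bounded by $|\lambda|^n(\|\mu\|+\|\nu\|)^n$. Hence $P_n$ is homogeneous of weight $n$.

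The polynomials $P_n$ extend $\star$ to an associative operation on all real sequences, with neutral element $0$. We use the standard description of such graded group laws by invariant vector fields; see \cite{FM15,MS17} for the case of universal products.

\begin{defi}
The \emph{generators} of $\star$ are the derivations $R_k$ and $L_k$, $k\ge1$, of $\R[m_1,m_2,\dots]$ given by
\[
(R_k\phi)(m)=\partial_{m'_k}\phi(m\star m')\big|_{m'=0},\qquad(L_k\phi)(m)=\partial_{m'_k}\phi(m'\star m)\big|_{m'=0}.
\]
\end{defi}

They lower the weight by $k$. At $m=0$ we have $R_km_n=L_km_n=\delta_{kn}$.

\begin{lemma}\label{lem:gen}
We have $[L_j,R_k]=0$ for all $j$ and $k$. The operation $\star$ is determined by the generators $R_k$.
\end{lemma}

\begin{proof}
By associativity $R_k$ commutes with the left translations $m\mapsto m'\star m$. Differentiating in $m'_j$ gives the first claim.

For a real sequence $t$, the derivation $\sum_kt_kR_k$ is locally nilpotent. Its time one flow $\Psi_t$ also commutes with left translations, so $\Psi_t(m)=m\star\Psi_t(0)$. The $n$-th entry of $\Psi_t(0)$ is $t_n$ plus a polynomial in $t_1,\dots,t_{n-1}$. Hence every sequence is of the form $\Psi_t(0)$.
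\end{proof}

\subsection{Locality of the generators}

We let the generators act coefficientwise on the formal series
\[
G(z)=z^{-1}+\sum_{n\ge1}m_nz^{-n-1}.
\]
We give $z^{-1}$ the weight $1$ and the derivative $G^{(j)}$ the weight $j+1$.

\begin{theorem}\label{thm:local}
The series $r_k=R_kG$ and $l_k=L_kG$ are polynomials in $z^{-1},G,G',\dots,G^{(k)}$ with constant coefficients, homogeneous of weight $k+1$. At $G=1/z$ both are equal to $z^{-k-1}$.
\end{theorem}

\begin{proof}
The last statement restates the values at $m=0$. By symmetry it suffices to treat $R_k$.

Fix $\nu$ with $\|\nu\|\le1$. For a polynomial $f$, the function $\epsilon\mapsto\int f\,d(\mu\star D_\epsilon\nu)$ is a polynomial of degree at most $\deg f$. Let $\Lambda(f)$ be its coefficient of $\epsilon^k$, and put
\[
W(z)=\sum_{j\ge0}\Lambda(y^j)\,z^{-j-1}.
\]
As a function of $\nu$, the series $W$ is a combination of the monomials of weight $k$ in the moments of $\nu$, and the coefficient of $m_k(\nu)$ is $R_kG$. These monomials are linearly independent functions of $\nu$. So it is enough to prove the claim for $W$.

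\smallskip\noindent\emph{Step 1: rationality.}
Let $\mu=\frac1n\sum_{i=1}^n\delta_{x_i}$ and put $x_0=0$. By \ref{C3},
\begin{equation}\label{eq:sup}
\Bigl|\int f\,d(\mu\star D_\epsilon\nu)\Bigr|\le\sup\bigl\{|f(y)|:|y-x_i|\le|\epsilon|\text{ for some }0\le i\le n\bigr\}.
\end{equation}
So $\Lambda$ vanishes on all multiples of $Q(y)=\prod_{i=0}^n(y-x_i)^{M_i}$, provided that all $M_i\ge k+1$. It follows that
\[
Q(z)W(z)=\Lambda\Bigl(\frac{Q(z)-Q(y)}{z-y}\Bigr).
\]
The right hand side is a polynomial in $z,x_1,\dots,x_n$. Hence $W$ is a Laurent polynomial in the independent variables $u_i=z-x_i$, $0\le i\le n$, and it is homogeneous of degree $-k-1$. With $u=z-y$ the last formula reads
\begin{equation}\label{eq:test}
W=\Lambda(f),\qquad f=\frac1u\Bigl(1-\prod_{i=0}^n\bigl(1-u/u_i\bigr)^{M_i}\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: no positive powers occur.}
Fix $l\in\{0,\dots,n\}$. Let $u_l\to\infty$ while the other $u_i$ are fixed, real and nonzero. In \eqref{eq:test} choose $M_i=k+1$ for $i\ne l$, and $M_l=n(k+1)$.

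As a polynomial in $u$, $f$ has fixed degree and convergent coefficients. So it stays bounded on the sets $|u-u_i|\le1$ with $i\ne l$. On the set $|u-u_l|\le1$, the factor with index $l$ is at most $|u_l|^{-n(k+1)}$, and the product of the other factors is $O(|u_l|^{n(k+1)})$. So $f$ stays bounded there too.

By \eqref{eq:sup}, the polynomials $\epsilon\mapsto\int f\,d(\mu\star D_\epsilon\nu)$ are uniformly bounded on $[-1,1]$. Their degrees are bounded, so their coefficients are bounded as well. Thus $W$ stays bounded, and it contains no positive power of $u_l$.

\smallskip\noindent\emph{Step 3: symmetry.}
We now know that $W$ is a homogeneous polynomial of degree $k+1$ in $z^{-1},u_1^{-1},\dots,u_n^{-1}$, symmetric in the last $n$ variables. For $n\ge k+1$ it is therefore a unique polynomial $W_n$ in $z^{-1}$ and the normalized power sums $\frac1n\sum_{i\ge1}u_i^{-j}$, $1\le j\le k+1$. These power sums are nonzero multiples of $G,\dots,G^{(k)}$.

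Repeating each atom $n'$ times shows that $W_{nn'}=W_n$. So $W_n$ does not depend on $n$. Every measure in $\PM$ is a limit, in moments, of the measures just considered. Hence $W=W_n$ holds identically in the moments.
\end{proof}

\begin{remark}\label{rem:jets}
The series $G$ with finitely many nonzero coefficients have arbitrary jets at every real point $z\ne0$. So a relation between $z,G,G',\dots$ which holds for all series is an identity in independent variables. This applies to the relations $[L_j,R_k]G=0$, and equally after the substitution $F=1/G$. Note also that the generators commute with $d/dz$.
\end{remark}

\section{Classification of convolutions}\label{sec:class}

We have seen that all operations listed in Theorem~\ref{thm:B} are convolutions. In this section we show that $\star$ is one of them. We use both $G$ and $F=1/G$. Note that $R_kF=-F^2r_k$ is a polynomial in $z^{-1},F^{\pm1},F',F'',\dots$, and that it equals $-z^{1-k}$ at $F=z$.

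\subsection{Convolution with point masses}

\begin{lemma}\label{lem:first}
There are $\alpha,\alpha'\in\{0,1\}$ such that
\[
R_1F=-\alpha F'-(1-\alpha),\qquad L_1F=-\alpha'F'-(1-\alpha').
\]
If $\alpha'=1$, then no $r_k$ depends explicitly on $z$. If $\alpha'=0$, then there are real numbers $a_k$ such that
\begin{equation}\label{eq:firstorder}
R_kF=-z^{1-k}(a_kF'+1-a_k),\qquad k\ge1.
\end{equation}
The same statements hold with $(\alpha',R_k)$ replaced by $(\alpha,L_k)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:local},
\[
r_1=-\alpha G'+\beta G^2+\xi z^{-1}G+\eta z^{-2}.
\]
Let $f\ge0$ be a polynomial which vanishes at $1$. Then $\epsilon\mapsto\int f\,d(\delta_1\star\delta_\epsilon)$ has a minimum at $\epsilon=0$. Its derivative there is the sum of the residues of $fr_1$ for $G=1/(z-1)$, which is $-\xi f(0)+\eta f'(0)$. The choices $f=(y^2-1)^2$ and $f=(y-1)^2$ give $\xi=\eta=0$. The value at $G=1/z$ gives $\beta=1-\alpha$. This is the formula for $R_1F$, so far with real $\alpha$. The same argument applies to $L_1$.

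Put $\rho=R_kF$. The relation $[L_1,R_k]F=0$ reads
\[
\alpha'\,\partial_z\rho=(1-\alpha')\,\partial_F\rho,
\]
where the derivatives are partial derivatives. If $\alpha'\ne0$, then comparing the highest powers of $z^{-1}$ shows that $\partial_z\rho=0$. It follows that $\partial_F\rho=0$ whenever $\alpha'\ne1$.

Suppose that $\partial_F\rho=0$. The part of $r_k$ of degree $d$ in $G,G',\dots$ contributes the part of $\rho$ of degree $2-d$ in $F,F',\dots$. Since $F$ does not occur in $\rho$, we have $d\le2$. We examine the three possible degrees.
\begin{itemize}
\item The part with $d=0$ is a multiple of $z^{-k-1}F^2$, so it vanishes.
\item The part with $d=1$ is a combination of the terms $z^{j-k}F^2G^{(j)}$. Such a term contains the monomial $z^{j-k}(F')^jF^{1-j}$, so only $j=1$ can occur.
\item The part with $d=2$ depends on $z$ alone, so it is a multiple of $z^{1-k}$.
\end{itemize}
Together with the value at $F=z$, this proves \eqref{eq:firstorder}. For $k=2$ the expression \eqref{eq:firstorder} does depend on $z$. Hence $\alpha'\ne1$ implies $\alpha'=0$.
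\end{proof}

If $\alpha=1$, then $l_2$ does not depend explicitly on $z$. By Theorem~\ref{thm:local} we then have
\begin{equation}\label{eq:l2}
l_2=aG''+bGG'+cG^3,\qquad2a-b+c=1.
\end{equation}

\subsection{The Boolean, monotone and antimonotone cases}

\begin{prop}
The convolution $\star$ is Boolean if $(\alpha,\alpha')=(0,0)$, monotone if $(\alpha,\alpha')=(1,0)$, and antimonotone if $(\alpha,\alpha')=(0,1)$.
\end{prop}

\begin{proof}
Let $\alpha'=0$, so that \eqref{eq:firstorder} holds with $a_1=\alpha$.

Suppose that $\alpha=0$. Then also $L_jF=-z^{1-j}(b_jF'+1-b_j)$. Comparing the coefficients of $F'$ and the constant terms in $[L_j,R_k]F=0$, we find
\[
a_kb_j(j-k)=0,\qquad a_k(j-1)=b_j(k-1).
\]
For $k\ge2$ choose $j\ge2$ with $j\ne k$. Then $a_k=0$. Thus $R_kF=-z^{1-k}$ for all $k$.

Suppose that $\alpha=1$. By \eqref{eq:l2},
\[
\lambda:=L_2F=aF''-\frac{2a(F')^2-bF'+c}F.
\]
Write $R_kF=-AF'-B$, with $A=a_kz^{1-k}$ and $B=(1-a_k)z^{1-k}$. The relation $[L_2,R_k]F=0$ becomes
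\[
B\,\partial_F\lambda+(A'F'+B')\,\partial_{F'}\lambda+a\,(2A'F''+A''F'+B'')=0.
\]
The coefficient of $z^{1-k}$ is $(1-a_k)\,\partial_F\lambda$. Now $\partial_F\lambda\ne0$, because $2a-b+c=1$. Thus $R_kF=-z^{1-k}F'$ for all $k$.

Since $F_\nu=z-\sum_km_k(\nu)z^{1-k}$ up to terms nonlinear in the moments, these are the generators of $\uplus$ and of $\triangleright$, respectively. So Lemma~\ref{lem:gen} identifies $\star$. The third case follows by passing to the opposite operation.
\end{proof}

\subsection{The Burgers hierarchy}

\begin{prop}\label{prop:burgers}
If $\alpha=\alpha'=1$, then there is $\omega\in[0,1]$ such that
\begin{equation}\label{eq:burgers}
r_2=l_2=\frac\omega2\,G''-(1-\omega)\,GG',
\end{equation}
and $\star=\boxplus_\gamma$ with $\omega=1/(1+\gamma)$.
\end{prop}

\begin{proof}
Each $r_k$ is a nonzero polynomial in $G,G',\dots$ of weight $k+1$. It commutes with $l_2$ in the sense of Appendix~\ref{app:diff}. If two polynomials commute, then so do their parts of highest degree.

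If $c\ne0$ in \eqref{eq:l2}, then the part of highest degree of $r_3$ commutes with $G^3$. This contradicts Lemma~\ref{lem:sym}(i). Hence $c=0$, and $l_2$ has the form \eqref{eq:burgers} for some real $\omega$.

The polynomials of weight $k+1$ which commute with $l_2$ form a space of dimension at most one. Indeed, a nonzero element of this space has a nonzero coefficient of $G^{k-1}G'$ if $\omega\ne1$, by Lemma~\ref{lem:sym}(ii). It has a nonzero coefficient of $G^{(k)}$ if $\omega=1$, by Lemma~\ref{lem:sym}(iii). The value at $G=1/z$ then fixes $r_k$. In particular $r_2=l_2$. By Lemma~\ref{lem:gen}, there is at most one convolution with $\alpha=\alpha'=1$ and given $\omega$.

In terms of moments, with $m_0=1$, equation \eqref{eq:burgers} says that
\begin{equation}\label{eq:R2}
R_2m_n=\frac\omega2\,n(n-1)\,m_{n-2}+\frac{1-\omega}2\,n\sum_{j=0}^{n-2}m_jm_{n-2-j}.
\end{equation}
By homogeneity it follows that, for centered $\mu$ and $\nu$, variances add and
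\begin{equation}\label{eq:m4star}
m_4(\mu\star\nu)=m_4(\mu)+m_4(\nu)+(4+2\omega)\,m_2(\mu)m_2(\nu).
\end{equation}

Let $\nu=\frac12(\delta_{-1}+\delta_1)$. By \ref{C3} the measure $\nu\star\nu$ is supported in $[-2,2]$. So $6+2\omega=m_4\le4m_2=8$, that is, $\omega\le1$.

Next let $\mu=(1-p)\delta_0+p\delta_1$ and $f(y)=y^4(y-1)^2$. Computing the residue of $fr_2$ at $1$, we get
\[
0\le\int f\,d(\mu\star D_\epsilon\nu)=\epsilon^2\bigl(\omega p+(1-\omega)p^2\bigr)+O(\epsilon^3).
\]
Letting first $\epsilon\to0$ and then $p\to0$ gives $\omega\ge0$.

Finally, choose $\gamma\in[0,\infty]$ with $\omega=1/(1+\gamma)$. Point masses act by translation on both sides of the convolution $\boxplus_\gamma$, so it has $\alpha=\alpha'=1$. By \eqref{eq:m4} and \eqref{eq:m4star} its parameter is $\omega$. Hence $\star=\boxplus_\gamma$.
\end{proof}

This proves Theorem~\ref{thm:B}. Corollary~\ref{cor:C} follows from it together with Proposition~\ref{prop:induced}, Example~\ref{exa:five} and Theorem~\ref{thm:A}.

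\begin{remark}
Neither \ref{C2} nor \ref{C3} can be dropped. The addition of quantile functions satisfies \ref{C1} and \ref{C3}. The $t$-deformed free convolutions of Bo\.zejko and Wysocza\'nski \cite{BW01} satisfy \ref{C1} and \ref{C2}.
\end{remark}

\section{Central limit theorem}\label{sec:CLT}

Let $\star$ be a convolution. In the notation of Lemma~\ref{lem:gen}, write the moment sequence of $\mu$ as $\Psi_t(0)$. Then $t_n$ is a polynomial of weight $n$ in the moments, and $\mu^{\star N}$ corresponds to $Nt$. Thus the $t_n$ are the cumulants of $\star$, and they are extensive in the sense of \cite{HL}.

If $\mu$ is centered with variance one, then $D_{1/\sqrt N}(\mu^{\star N})$ has the cumulants $N^{1-n/2}t_n$. So its moments converge to the sequence $(g_n)$ obtained by running the flow of $R_2$ from $0$ for unit time. We call this sequence the \emph{central limit} of $\star$.

Recall that, for $-1\le q\le1$, the standard $q$-Gaussian law \cite{BS91} has fourth moment $2+q$ and sixth moment $5+6q+3q^2+q^3$.

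\begin{corollary}
The $q$-Gaussian law is the central limit of a convolution if and only if $q\in\{-1,0,1\}$.
\end{corollary}

\begin{proof}
The central limit of $\uplus$ is the Bernoulli law, which is the case $q=-1$. For $\triangleright$ and $\triangleleft$ it is the arcsine law, with $g_4=3/2$ and $g_6=5/2$. The value of $g_4$ would force $q=-1/2$, and then the sixth moment would be $21/8$.

For $\boxplus_\gamma$, the moments along the flow are $g_nt^{n/2}$. So \eqref{eq:R2} gives
\[
g_n=\omega(n-1)g_{n-2}+(1-\omega)\sum_{j=0}^{n-2}g_jg_{n-2-j},
\]
and therefore $g_4=2+\omega$ and $g_6=5+7\omega+3\omega^2$. Agreement with the $q$-Gaussian law requires $q=\omega$ and $\omega^3=\omega$. This leaves the semicircle law and the normal law, which do occur.
\end{proof}

The obstructions of \cite{LM96} and \cite{Ora05} each concern one particular candidate for a $q$-convolution. The corollary excludes every candidate which satisfies \ref{C1}--\ref{C3}.

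\section{Open problems}

\begin{enumerate}[label=\arabic*.]
\item Find a closed formula for the weights $t_\gamma(\sigma;\bi)$. We have not shown that they are independent of the ultrafilter.
\item Is $\circledast_\gamma$ the only product with properties (i) and (ii) of Theorem~\ref{thm:A}?
\item Classify multiplicative convolutions on the unit circle, and additive convolutions on $\R^2$, under analogous axioms.
\item The error in Proposition~\ref{prop:det} disappears only in the limit. Is there an exact version for fixed $K$? This would bear on the positivity conjecture for the addition of $\beta$-matrices stated in \cite{BCG22}.
\end{enumerate}

\appendix

\section{Dirichlet means}\label{app:dir}

Let $g_1,\dots,g_K$ be independent gamma variables with shape parameters $c_j>0$. Put $g=\sum g_j$ and $c=\sum c_j$. The vector $w=(g_j/g)_j$ has the Dirichlet distribution with parameters $c_j$, and it is independent of $g$. Computing $\E\exp(-\sum g_j(t_j-1))$ in two ways gives
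\begin{equation}\label{eq:dir}
\E\Bigl(\sum_jw_jt_j\Bigr)^{-c}=\prod_jt_j^{-c_j},\qquad t_j>0.
\end{equation}
The same representation shows that $w=(B,(1-B)w')$, where $B\sim\mathrm{Beta}(c_1,c-c_1)$ and $w'$ is an independent Dirichlet vector with parameters $c_2,\dots,c_K$.

For $\mu=\frac1K\sum\delta_{x_j}$ put $X_\mu=\sum w_jx_j$, with $w\sim\Dir_K(\gamma/K)$. Then \eqref{eq:dir} is the identity \eqref{eq:MK}. In particular the moments of $X_\mu$ are polynomials in the moments of $\mu$ which do not depend on $K$. So the distribution of $X_\mu$, and with it \eqref{eq:MK}, extends by weak continuity to all probability measures on a given compact interval. This is the identity of Cifarelli and Regazzini \cite{CR90}.

\begin{lemma}\label{lem:onestep}
Let $\Lambda\ge1$ and $\gamma>0$. There is a constant $C=C(\Lambda,\gamma)$ with the following property. Let $K\ge2$ and $0<\theta\le\gamma/K$. Let $t_1,\dots,t_K$ have a common distribution $\rho$ on $[\Lambda^{-1},\Lambda]$, and let $w\sim\Dir_K(\theta)$ and $B\sim\mathrm{Beta}(\theta,(K-1)\theta)$, all independent. Put
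\[
\psi(B)=\exp\Bigl(-K\theta\int\log(1-B+Bt)\,\rho(dt)\Bigr).
\]
Then
\[
\Bigl|\log\E\psi(B)+\theta\,\E\log\sum_jw_jt_j\Bigr|\le C\theta^2.
\]
\end{lemma}

\begin{proof}
We use Hoeffding's lemma: if $V$ takes values in an interval of length $d$, then
\[
0\le\log\E e^{-\theta V}+\theta\,\E V\le\theta^2d^2/8.
\]
Put $Z=\E(\sum w_jt_j)^{-\theta}$. Then $\log Z=-\theta\,\E\log\sum w_jt_j+O(\theta^2)$. Apply \eqref{eq:dir} first to $(B,1-B)$ and then to $w$. This gives
\[
Z=\E\Bigl(1-B+B\sum_jw_jt_j\Bigr)^{-K\theta}=\E\prod_j(1-B+Bt_j)^{-\theta}=\E\Bigl(\int(1-B+Bt)^{-\theta}\rho(dt)\Bigr)^K.
\]
For fixed $B$, the function $t\mapsto\log(1-B+Bt)$ takes values in an interval of length at most $B\Lambda^2$. Hence
\[
Z=\E\bigl[\psi(B)e^{\delta(B)}\bigr],\qquad0\le\delta(B)\le K\theta^2B^2\Lambda^4/8.
\]
Now $\Lambda^{-\gamma}\le\psi\le\Lambda^\gamma$ and $\delta\le\gamma^2\Lambda^4/8$. Moreover $\E B^2\le\E B=1/K$, so that $\E\delta(B)\le\theta^2\Lambda^4/8$. Therefore $1\le Z/\E\psi(B)\le1+O(\theta^2)$, with a constant which depends only on $\Lambda$ and $\gamma$.
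\end{proof}

\section{Commuting differential polynomials}\label{app:diff}

Let $D$ be the derivation of $\R[G,G',G'',\dots]$ with $DG^{(j)}=G^{(j+1)}$. For a polynomial $s$ write $s_j=\partial s/\partial G^{(j)}$ and $s_*(v)=\sum_js_jD^jv$. Two polynomials $s$ and $v$ \emph{commute} if $s_*(v)=v_*(s)$. This is what the relation $[L_j,R_k]G=0$ says about $l_j$ and $r_k$.

Statements like the following are standard in the symmetry approach to evolution equations \cite{Olv77,SaW98}. We include the short proofs.

\begin{lemma}\label{lem:sym}
Let $s\ne0$ be of weight $k+1\ge2$ and homogeneous with respect to the degree.
\begin{enumerate}[label=\rm(\roman*)]
\item If $s$ commutes with $G^3$, then $k\le2$.
\item If $s$ commutes with $GG'$, then $s$ is a multiple of $G^{k-1}G'$.
\item If $s$ commutes with $G''$, then $s$ is a multiple of $G^{(k)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $G^e\sigma$ be the part of $s$ with the highest power of $G$, where $\sigma$ has degree $d$ in $G',G'',\dots$. For $j\ge1$, $D^j(G^3)$ equals $3G^2G^{(j)}$ plus terms of lower degree in $G$. Comparing the coefficients of $G^{e+2}$ in $s_*(G^3)=3G^2s$ gives $e+3d=3$. If $(e,d)=(3,0)$, then $k=2$. If $(e,d)=(0,1)$, then $s$ is a multiple of $G^{(k)}$. In that case $D^k(G^3)=3G^2G^{(k)}$, which forces $k=1$.

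(ii) After cancelling $G\,Ds$, the condition reads
\[
\sum_{j\ge1}s_j\sum_{i=1}^j\binom jiG^{(i)}G^{(j+1-i)}=G's.
\]
The inner sum is $(G')^2$ for $j=1$. For $j\ge2$ it is $(j+1)G'G^{(j)}$ plus terms free of $G'$. So each monomial $\prod(G^{(j)})^{e_j}$ of $s$ with maximal $e_1$ satisfies
\[
e_1+\sum_{j\ge2}(j+1)e_j=1,
\]
and it is therefore equal to $G^{k-1}G'$. This monomial satisfies the condition itself. Subtracting a suitable multiple of it leaves a solution free of $G'$, which must vanish by the same argument.

(iii) The condition reads $\sum_{i,j}s_{ij}G^{(i+1)}G^{(j+1)}=0$. Suppose that $s$ has degree at least $2$, and let $N$ be maximal with $s_N\ne0$. The coefficient of $(G^{(N+1)})^2$ gives $s_{NN}=0$. The coefficient of $G^{(N+1)}$ then gives $Ds_N=0$. So $s_N$ is constant, although it is nonzero and homogeneous of positive degree. This contradiction shows that $s$ is linear.
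\end{proof}

\end{document}
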